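# CAT(0) 4-manifolds are smoothly Euclidean

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every topological 4-manifold with an upper curvature bound is smoothable, and that the metric singles out a diffeomorphism type. For a complete manifold of nonpositive curvature, the universal cover of this smoothing is diffeomorphic to the standard $\mathbb R^4$. The result extends to Busemann spaces and to spaces with convex geodesic bicombings.

## 1. Introduction

Lytchak, Nagano and Stadler [LNS], building on P. Thurston [Th], proved that a CAT(0) space which is a topological 4-manifold is homeomorphic to $\mathbb R^4$. The strongest extension I know is due to Fujioka and Gu [FG]. They obtain the same conclusion for Busemann spaces, and more generally for complete spaces with a *convex bicombing*. By this we mean a choice of constant-speed geodesics $\sigma_{xy}:[0,1]\to X$, closed under reversal and passage to subsegments, such that $t\mapsto d(\sigma_{xy}(t),\sigma_{x'y'}(t))$ is always convex [DL].

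These theorems do not say whether a closed locally CAT(0) 4-manifold is smoothable, or which smooth $\mathbb R^4$ covers it. For polyhedral metrics both answers are known: a triangulated 4-manifold is smoothable, and the cover is standard by Stone's theorem [St]. For general metrics I know of no result on either question. We answer both.

**Theorem A.** *Let $X$ be a topological 4-manifold with a complete metric that is CAT(0) or, more generally, has a convex bicombing. Let $\Gamma$ act freely and properly discontinuously on $X$ by isometries preserving the bicombing. Then there is a homeomorphism $X\to\mathbb R^4$ that conjugates $\Gamma$ to a group of diffeomorphisms of the standard $\mathbb R^4$.*

The theorems of [LNS] and [FG] are the case $\Gamma=1$. By the Cartan–Hadamard theorem, Theorem A gives every closed locally CAT(0) or locally Busemann 4-manifold a smooth structure with standard universal cover.

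Call a connected topological 4-manifold $M$ with a compatible metric *admissible* if

- **(a)** its curvature is locally bounded above, that is, every point has a CAT($\kappa$) neighbourhood for some $\kappa$; or
- **(b)** $M=X/\Gamma$ with $X$ and $\Gamma$ as in Theorem A.

**Theorem B.** *To every admissible $M$ one can associate a smooth manifold $M^{\rm sm}$ homeomorphic to $M$. Its diffeomorphism type depends only on the metric and, in case (b), the bicombing. Moreover:*

1. *if $M$ is Riemannian, then $M^{\rm sm}$ is diffeomorphic to $M$;*
2. *in case (b), $X^{\rm sm}$ is a smooth covering space of $(X/\Gamma)^{\rm sm}$;*
3. *$X^{\rm sm}$ is diffeomorphic to the standard $\mathbb R^4$.*

**Corollary C.** *A topological 4-manifold carries a metric of curvature locally bounded above if and only if it is smoothable. Every homology 4-manifold of curvature locally bounded above is homeomorphic to a simplicial complex.*

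Thus neither the $E_8$-manifold nor $E_8\#E_8$ carries a CAT(1) metric. In dimensions at least five there are closed locally CAT(0) manifolds that are not smoothable, and ones not covered by Euclidean space [DJ].

Davis, Januszkiewicz and Lafont [DJL, §6] asked whether the universal cover of a closed locally CAT(0) 4-manifold can be (1) not homeomorphic to $\mathbb R^4$, or (2) homeomorphic but not diffeomorphic to it. Part (1) was answered in [LNS]. Theorem B answers (2) negatively for the smoothing determined by the metric. We make no claim about smooth structures unrelated to the metric.

**Outline.** Topological submersions with 3-dimensional fibres can be smoothed (§3). A function that decreases along geodesics to a nearby point is such a submersion (§6). We construct a global function with this property outside a family of disjoint patches (§5). Replacing the patches by smooth models gives a smoothing (§7). The same construction on $M\times\mathbb R$ proves uniqueness (§8). Theorem A follows by comparing a $\Gamma$-invariant function with the distance from a point.

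The known topology of distance spheres is an input (Lemma 2.1). The preprint [FG] is needed only for bicombed spaces that are not CAT(0).

## 2. Preliminaries

Manifolds are second countable. "Near $A$" means on a neighbourhood of $A$. A family of sets is *discrete* if every point has a neighbourhood meeting at most one member. Cell-like maps are proper and surjective. We write $d_p=d(p,\cdot)$, and $B,\bar B,S$ for balls and spheres.

Let $M$ be admissible. A *segment* is a shortest path, which in case (b) must be the image of a bicombing geodesic. When a centre $p$ is understood, $c_r(y)$ is the point of the segment $[p,y]$ at distance $r$ from $p$.

**Lemma 2.1.** *There is a $\frac1{10}$-Lipschitz function $\varrho:M\to(0,1]$ such that the following hold for all $p$.*

- **(G1)** *The ball $\bar B(p,10\varrho(p))$ is compact. Any two of its points are joined by a unique segment, which lies in the ball and depends continuously on its endpoints.*
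- **(G2)** *Distance functions from points of this ball are convex along these segments.*
- **(G3)** *For $0<r<R\le10\varrho(p)$, the sphere $S(p,R)$ is homeomorphic to $S^3$ and $c_r:S(p,R)\to S(p,r)$ is cell-like. In particular, segments from $p$ extend to length $10\varrho(p)$.*

*Proof.* (G1) and (G2) hold for small $\varrho$. For CAT(0) manifolds, (G3) is [LNS, Corollary 1.5 and its proof]. Case (a) reduces to this as in [LNS, Corollary 1.8]. Indeed, by [LS] a small open ball around $p$ becomes a complete CAT(0) space after a conformal change depending only on $d_p$. This change preserves the spheres around $p$ and the segments from $p$.

In case (b) we work in $X$. By [FG, §7], $X\cong\mathbb R^4$ and all its distance spheres are 3-manifolds. We recall how (G3) follows; compare [Th].

For $z\in S(p,r)$ let $C=\{y\in\bar B(p,R):z\in[p,y]\}$. The sets $C$, $B(p,R)$ and $B(p,R)\setminus C$ are contractible. By duality, $C\cap B(p,R)$ has vanishing compactly supported Čech cohomology. Hence $c_r^{-1}(z)=C\cap S(p,R)$ has the Čech cohomology of a point. So $c_r$ is bijective on components and surjective on fundamental groups. Since $X$ is one-ended and simply connected at infinity, all the spheres are simply connected, hence homeomorphic to $S^3$.

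An acyclic map of closed 3-manifolds has only finitely many non-cellular fibres [Wr]. Thus, for a small open 3-ball $D$ around $z$, the set $c_r^{-1}(D\setminus z)$ is simply connected. By van Kampen's theorem, $\pi_1(c_r^{-1}D)$ is a free factor of $\pi_1(S^3)$. So the acyclic open set $c_r^{-1}D$ is contractible, and $c_r^{-1}(z)$ is cell-like. ∎

Fix such a $\varrho$. The maximum of two such functions is another, and every object defined below remains valid when $\varrho$ is increased. So the choice will not matter.

We use the following results from geometric topology.

**(Q1)** A cell-like map of manifolds is a homotopy equivalence over every open set [Da]. If both manifolds have dimension 3, or both have dimension 4, it can be approximated by homeomorphisms to within any positive continuous function. See [Ar, Si], together with the Poincaré conjecture, and [Qu].

**(Q2)** (Bing's criterion [Da].) A surjection $q:S\to L$ of compact metric spaces is a uniform limit of homeomorphisms if and only if, for each $\varepsilon>0$, some homeomorphism $h$ of $S$ satisfies $d(qh,q)<\varepsilon$ and $\operatorname{diam}h(q^{-1}z)<\varepsilon$ for all $z$.

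**(Q3)** (Ungar, Ferry; see [LNS, §3.3].) Let $\pi$ be an open surjection from a finite-dimensional compact metric space onto an interval or rectangle, with fibres homeomorphic to $S^3$. Suppose that every neighbourhood $U$ of any point contains a neighbourhood $U_1$ such that each nonempty $U_1\cap\pi^{-1}(b)$ contracts in $U\cap\pi^{-1}(b)$. Then $\pi$ is a fibre bundle.

**(Q4)** Let $\tau$ be a simplex. Call a smooth structure on an open subset of $S^3\times\tau$ *sliced* if the projection to $\tau$ is a smooth submersion. Let $C\subset S^3$ be closed. Then compatible sliced structures, given over the proper faces of $\tau$ and near $C\times\tau$, extend to $S^3\times\tau$ after shrinking the neighbourhood of $C\times\tau$.

This is Kirby–Siebenmann's theory of sliced families [KS, Essays II and V] in dimension 3. Restriction of structures to germs along $C$ is a Kan fibration. Both complexes are contractible because $\mathrm{Top}(3)/\mathrm O(3)$ is, by Hatcher's theorem [Ha].

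**(Q5)** Connected noncompact 4-manifolds are smoothable [Qu]. Every diffeomorphism of $S^3$ extends over $D^4$ [Ce].

**Lemma 2.2.** *Let $\phi:Y'\to Y$ be a surjection of compact metric spaces. Suppose that over an open set $O$ it is a cell-like map of 3-manifolds, and that it is injective over $Y\setminus O$. Then $Y'\cong Y$.*

*Proof.* Over $O$, use (Q1) to replace $\phi$ by a homeomorphism within $\operatorname{dist}(\phi(\cdot),Y\setminus O)$ of $\phi$. The result is a continuous bijection. ∎

## 3. Smoothing submersions

**Proposition 3.1.** *Let $\pi:Y\to\mathbb R^k$ be a topological submersion with 3-dimensional fibres, and let $A\subset Y$ be closed. Let $\alpha$ be a smooth structure near $A$ for which $\pi$ is a smooth submersion. Then $Y$ has a smooth structure, equal to $\alpha$ near $A$, for which $\pi$ is a smooth submersion.*

*Proof.* Such structures form a sheaf, so compatible germs along the members of a locally finite closed cover can be glued. By induction it suffices to extend the germ from $A$ to $A\cup K$, where $K$ is compact and lies in a product chart. For this we need a structure on the chart equal to $\alpha$ near $A\cap K$. We may therefore assume that $Y=S^3\times\mathbb R^k$ and that $A$ is compact.

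Fix a compact neighbourhood $A_1$ of $A$ in the domain of $\alpha$, and an $\alpha$-smooth Ehresmann connection $\nabla$ on that domain. Triangulate $\mathbb R^k$ finely. For a simplex $\tau$ with closed star $\operatorname{St}\tau$, let $C_\tau$ be the projection to $S^3$ of $A_1\cap(S^3\times\operatorname{St}\tau)$. Then $C_\tau\times\tau$ lies in the domain of $\alpha$, and $C_\tau\subset C_{\tau'}$ for each face $\tau'$ of $\tau$.

By (Q4) and induction over skeleta, there are compatible sliced structures $\beta_\tau$ on $S^3\times\tau$, equal to $\alpha$ near $A_1$. Choose connections for the $\beta_\tau$ that are compatible with restriction to faces and equal to $\nabla$ near $A_1$. This is again an induction. In a trivialization, a connection is a 1-form on $\tau$ with values in vector fields on $S^3$. Compatible forms on the faces extend to $\tau$, and one patches with $\nabla$ by a cutoff.

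Let $(\theta_u)$ be a smooth partition of unity subordinate to the open stars of the vertices $u$, and put $\lambda(b)=\sum\theta_u(b)u$. The smooth map $\lambda$ preserves each simplex and locally takes values in a single simplex. Pulling back the $\beta_\tau$ along $\lambda$ therefore gives a smooth structure $\beta$ on $Y$ for which $\pi$ is a smooth submersion.

Let $h_b:S^3\to S^3$ be parallel transport along the straight path from $b$ to $\lambda(b)$. Then $H(x,b)=(h_b(x),b)$ is a homeomorphism of $Y$. If the triangulation is fine, transport starting near $A$ stays in the interior of $A_1$, where it is $\nabla$-transport. Hence near $A$ the map $H$ is a local diffeomorphism from $\alpha$ to $\beta$. The structure $H^*\beta$ is the one required. ∎

From now on $P$ is either a point or $\mathbb R$, with coordinate $t$. When $P$ is a point, $(h,t)$ just means $h$.

Let $N\to P$ be a smooth submersion with 4-dimensional fibres. A continuous function $h$ on $N$ is *steep* if locally there is a smooth vector field $\xi$, tangent to the fibres, with $\xi h\le-1$ in the sense of distributions. Equivalently, $h$ decreases at rate at least 1 along the flow of $\xi$. Such fields can be patched by partitions of unity. In a flow box one sees that $(h,t)$ is a topological submersion with 3-dimensional fibres, and a smooth submersion wherever $h$ is smooth.

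The next lemma is standard; compare [Wi].

**Lemma 3.2.** *Let $\xi h\le-2$ and let $D$ be closed. One can change $h$ in any given neighbourhood of $D$ so that it becomes smooth near $D$, stays smooth where it was smooth, and satisfies $\xi h\le-1$.*

*Proof.* Cover $D$ by a locally finite sequence of small flow boxes. In each in turn, replace $h$ by $h+\chi\,(h*\eta-h)$, where $\chi$ is a cutoff and $\eta$ a mollifier. Convolution preserves constant upper bounds for $\xi h$. The remaining term $(\xi\chi)(h*\eta-h)$ can be made smaller than $2^{-j}$ at step $j$. ∎

## 4. Descent and flat charts

Put $E=M\times P$, with points $e=(x,t)$. In §§4–5, functions on $E$ are continuous, and locally Lipschitz in $x$ locally uniformly in $t$.

Let $0<d(x,p)<\varrho(x)$. We say that $f$ *descends toward $p$ at $e$*, with rate $c>0$, if there are neighbourhoods $V$ of $e$ and $W$ of $p$ with the following property. Inside $V$, the function $f$ decreases at rate at least $c$ along every path $s\mapsto(\gamma(s),t')$, where $\gamma$ is a unit-speed segment ending in $W$.

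This condition is open in $(e,p)$. It is preserved by convex combinations and by maxima of functions. If $g$ is convex along segments near $[x,p]$ and $g(p)<g(x)$, then $g$ descends toward $p$ at $x$. In particular $d_p$ does.

A *flat chart* is a Lipschitz map $F:U=B(z,s)\to\mathbb R^4$, with $s\le\varrho(z)$, such that for distinct $x,y\in U$ and the unit-speed segment $\gamma$ from $x$ to $y$,
$$|F(x)-F(y)|\ge d(x,y),\qquad \Big|(F\circ\gamma)'-\frac{F(y)-F(x)}{d(x,y)}\Big|\le\frac12\quad\text{a.e.}$$
It is an open embedding, by invariance of domain. For $x,p\in U$ we define *linear descent* toward $p$ as above, with segments replaced by unit-speed straight lines in the chart heading for points of $F(W)$.

**Lemma 4.1.** *In a flat chart, $d_p$ and $|F-F(p)|^2$ descend toward $p$, both along segments and linearly.*

*Proof.* Two of the four claims are clear. Put $w(y)=(F(p)-F(y))/d(y,p)$, so that $|w(y)|\ge1$.

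Suppose $|w'-w(y)|\le\frac14$ and $s$ is small. Then $F^{-1}(F(y)+sw')$ is within $\frac34s$ of the point of $[y,p]$ at distance $s$ from $y$. So $d_p$ drops by at least $s/4$, which gives linear descent of $d_p$.

Along a segment from near $x$ to near $p$, the velocity of $F$ is within $\frac12$ of a vector close to $w(x)$. Its inner product with $w(x)$ is therefore bounded below by a positive constant. This gives descent of $|F-F(p)|^2$. ∎

Bi-Lipschitz charts on dense open sets are known in the CAT and Busemann settings [LN1, FG2]. We prove the version we need directly, starting from the distance embedding used in [LN1].

**Lemma 4.2.** *The union of the domains of flat charts is dense in $M$.*

*Proof.* Fix $x_0$, put $\ell=\varrho(x_0)$, and let $0<r\le\ell/10$. Let $p_1,\dots,p_m$ be an $\ell/4$-net in $\bar B(x_0,2\ell)$, and put $g_i=d_{p_i}$.

Given distinct $x,y\in\bar B(x_0,r)$, extend $[x,y]$ beyond $y$ to length $\ell$. Choose $p_i$ within $\ell/4$ of the endpoint. Convexity of $g_i$ gives
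$$\max_i\big(g_i(x)-g_i(y)\big)\ge\tfrac12d(x,y).\tag{4.1}$$

Choose $k$ with $e^{kr/2}>m$. By (4.1), the function $\sum_i e^{-k(g_i-g_i(x_0))}$ attains its minimum on $\bar B(x_0,r)$ at an interior point $z$. Taylor's formula gives $a_i>0$ and $C$ such that, near $z$,
$$g:=\sum a_i\,(g_i-g_i(z))\le C\,d_z^2 .$$
The function $g$ is convex and vanishes at $z$. Extending segments through $z$ gives $g\ge-Cd_z^2$.

Extending a segment in $B(z,s)$ by length $s$ at each end now shows that $g$ has slope $O(s)$ along it. Each summand of $g$ is convex. So, with $G=(g_i-g_i(z))_i$,
$$\text{the velocity of }G\text{ varies by }O(s)\text{ along any segment in }B(z,s).\tag{4.2}$$

Let $\Pi\subset\mathbb R^m$ be the closure of the set of nonnegative multiples of initial velocities of $G$ along segments from $z$. By (4.1) and (4.2), each $G(x)$ is within $O(d_z(x)^2)$ of $\Pi$. Conversely, each small $w\in\Pi$ is within $O(|w|^2)$ of some $G(x)$ with $d_z(x)=O(|w|)$. Taking midpoints of segments shows that $\Pi$ is convex. Extending segments through $z$ shows that $\Pi=-\Pi$. So $\Pi$ is a linear subspace.

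Any segment in $B(z,s)$ extends within $B(z,2s)$ to one of length at least $s$, whose $G$-chord is within $O(s^2)$ of $\Pi$. By (4.2), its $G$-velocities are within $O(s)$ of $\Pi$. Hence, for small $s$, the map $F=3\operatorname{pr}_\Pi\circ\,G$ satisfies both inequalities of a flat chart on $\bar B(z,s)$.

It remains to show that $\dim\Pi=4$. Given $x\in\bar B(z,s)$ and a unit vector $w\in\Pi$, there is $y$ with $d_z(y)=O(s)$ and $F(y)=F(x)+sw+O(s^2)$. For small $s$, the initial velocity of $F$ along $[x,y]$ has positive inner product with $w$.

Now let $u\in\Pi$ with $|u|<s/2$. The minimum of $|F-u|$ on $\bar B(z,s)$ is attained in the interior, so by the previous paragraph it is zero. Thus $F$ maps a neighbourhood of $z$ homeomorphically onto an open subset of $\Pi$. ∎

## 5. Scaffolds

A *field* is a continuous map $v:E\to M$ with $d(x,v(x,t))<\varrho(x)$. Its *zeros* are the points with $v(x,t)=x$. "Descends toward $v$ at $e$" means toward $v(e)$.

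**Definition 5.1.** A *prescaffold* consists of a field $v$, a function $f$ on $E$, a discrete family of open sets called *patches*, and a discrete family of arcs called *tracks*.

Each patch $O$ is labelled in one of two ways.

- A **radial** patch has a point $p$, a radius $R\le10\varrho(p)$ and a smooth structure on $S(p,R)$. We require $v\equiv p$ near $\bar O$, and $0<d(x,p)<R$ on $\bar O$.
- A **flat** patch has a flat chart $(U,F)$. We require $x,v(e)\in U$ for all $e=(x,t)\in\bar O$.

Tracks occur only when $P=\mathbb R$. A track is the graph $T=\{(p(t),t):a\le t\le b\}$ of a path, subject to three conditions.

- We have $f=0$ on $T$, and $f>0$ at all other nearby points of $M\times[a,b]$.
- Both endpoints lie in flat patches.
- If $e\in T$ lies in the closure of a patch, then that patch is flat, and near $e$ we have $f(x,t)=|F(x)-F(z)|^2$ for a fixed $z$.

A point $e$ is *good* if it lies in a patch or on a track, or if $f$ descends toward $v$ at $e$. In the last case, if $e$ lies on the boundary of a flat patch, we also require linear descent in that patch's chart. A *scaffold* is a prescaffold in which all points are good.

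**Proposition 5.2.** *Let $A$ be a closed set containing all zeros and tracks of a prescaffold, and suppose all points near $A$ are good. Then some scaffold agrees with the prescaffold near $A$.*

*Proof.* Let $D_0$ be a closed neighbourhood of $A$ consisting of good points. For the flat patches $O_i$, with charts $(U_i,F_i)$, choose a discrete family of open sets $W_i\supset\bar O_i$ such that $x,v(e)\in U_i$ on $\bar W_i$.

Cover $E\setminus\operatorname{int}D_0$ by compact sets $K_1,K_2,\dots$ with compact neighbourhoods $H_j$ that are locally finite and miss $A$. By Lemma 4.1 and openness, we can take them so small that for suitable distance functions $g_j$:

$(*)$ $g_j$ descends toward $v$ on $H_j$, and descends linearly on each $H_j\cap\bar W_i$.

At step $j$ we make all points of $D_0\cup K_1\cup\dots\cup K_j$ good by a change compactly supported in $\operatorname{int}H_j$. The change in $v$ can be made as small as we like, so all the conditions above persist. The closure of the $i$-th flat patch will stay in $W_i$. The data then stabilize locally, and the limit is a scaffold.

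Write $K,H,g$ for $K_j,H_j,g_j$. Let $D$ be the compact set of points of $H\cap(D_0\cup K_1\cup\dots\cup K_{j-1})$ that lie in no patch. By compactness there are $c,\eta\in(0,1)$ such that the following hold for every field $v'$ that is $\eta$-close to $v$:

- $f$ descends toward $v'$ with rate $c$ on $D$, and $g$ does so on $H$;
- at those of these points within $\eta$ of a flat patch $O_i$, the same holds for linear descent, and such points lie in $W_i$.

For $f$ in the second item, note that points of $D$ close to $O_i$ are close to $D\cap\partial O_i$.

*Changing the function.* Choose Lipschitz functions $\rho_1,\dots,\rho_m\ge0$ with sum 1 near $K$, whose supports lie in $\operatorname{int}H$ and have very small diameter. Choose disjoint nondegenerate closed intervals $I_1,\dots,I_m\subset(0,1)$, and smooth 1-periodic functions $\sigma_l$ with $\sigma_l'=1$ outside $I_l+\mathbb Z$. Put
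$$f_1=f+\Lambda\varepsilon\sum_l\rho_l\,\sigma_l(g/\varepsilon),\qquad C_{l,n}=\{e\in\operatorname{supp}\rho_l: g(e)/\varepsilon\in n+I_l\}.$$
The sets $C_{l,n}$ are compact and pairwise disjoint, and only finitely many are nonempty.

Outside these sets, along a unit-speed segment or chart line,
$$\dot f_1=\dot f+\Lambda\Big(\sum_l\rho_l\Big)\dot g+O(\Lambda\varepsilon)\quad\text{a.e.}$$
The implied constant does not depend on $\Lambda$ or $\varepsilon$. Choose $\Lambda$ with $\Lambda c>1+\sup|\dot f|$ near $H$. Then choose $\varepsilon$ so that the error is less than $c/2$. At every point of $(D\cup K)\setminus\bigcup C_{l,n}$, the function $f_1$ now descends toward each $v'$. It also descends linearly if the point is within $\eta$ of a flat patch.

*Changing the patches.* Give the sets $C_{l,n}$ small open neighbourhoods with disjoint closures. Since the supports are small, each $C_{l,n}$ meets the closure of at most one patch.

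If it meets one, add its neighbourhood to that patch. For a radial patch the label remains valid, because its requirements hold near $\bar O$. For a flat patch the added set has closure within $\eta$ of the old patch.

If it meets none, pick $e\in C_{l,n}$ and put $p=v(e)$. Slide the values of $v$ along segments to $p$, so that $v\equiv p$ near $C_{l,n}$. Do this away from all the other sets and patches. Declare a small neighbourhood of $C_{l,n}$ a new radial patch, with $R=2\varrho(p)$ and any smoothing of $S(p,R)$. This is legitimate because $d(x,v(x,t))$ is bounded away from zero on $H$. The change in $v$ tends to zero with the diameter of the supports.

All points of $D\cup K$ are now good for $f_1$. This completes step $j$. ∎

**Corollary 5.3.** *Every admissible $M$ has a scaffold.*

*Proof.* Choose $z$ in a flat chart. By (Q5), $M\setminus z$ is smoothable. Being connected and noncompact, it has a nowhere vanishing vector field. Exponentiating a small positive function times this vector field gives $v$ with
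$$0<d(x,v(x))<\min\{\varrho(x),d(x,z)\}.$$
Put $v(z)=z$ and $f=0$, and take a small ball around $z$ as a flat patch. Apply Proposition 5.2 with $A=\{z\}$. ∎

## 6. The resolution of a scaffold

Each patch $O$ has a smooth *model* $N_O$, with a submersion to $P$ and a cell-like map $\Phi:N_O\to O$.

For a flat patch, $N_O=O$ with the smooth structure given by $F\times\mathrm{id}$. For a radial patch,
$$N_O=\{(y,r,t)\in S(p,R)\times(0,R)\times P:(c_r(y),t)\in O\},\qquad\Phi(y,r,t)=(c_r(y),t).$$

Let $N=\bigsqcup N_O$, with one-point compactification $N\cup\{\infty\}$. Replace the patches by their models:
$$E'=\{(\Phi(n),n):n\in N\}\ \cup\ \Big(E\setminus\bigcup O\Big)\times\{\infty\}\ \subset\ E\times(N\cup\{\infty\}).$$
This space is locally compact, metrizable and finite-dimensional, and it contains $N$ as an open set. The projection $\Phi:E'\to E$ is cell-like. At a point outside $N$, preimages of neighbourhoods form a neighbourhood basis. Put $\tilde f=f\circ\Phi$. When $P$ is a point we write $M'$ for $E'$.

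**Proposition 6.1.** *In a scaffold, let $e$ lie in no patch and on no track. Then $e$ has a neighbourhood $V$ such that $\tilde f$ is steep on $N\cap\Phi^{-1}V$, and $(\tilde f,t)$ is a topological submersion with 3-dimensional fibres on $\Phi^{-1}V$.*

*Proof.* Write $e=(x_0,t_0)$ and $p=v(e)$, and assume $f(e)=0$. Steepness is an issue only when $e$ is on the boundary of a patch. For a radial patch use a multiple of $-\partial_r$. For a flat patch use a multiple of the constant vector $F(p)-F(x_0)$.

*Step 1: making the levels compact.* Put $r_0=d(p,x_0)$, $R=2\varrho(p)>r_0$ and $S=S(p,R)$. Choose a small $\delta>0$ and a compact interval $J$ around $t_0$ (or $J=P$ if $P$ is a point). We may assume that $f$ strictly increases along segments from $p$ within $\bar B(x_0,4\delta)\times J$. Put $r_\pm=r_0\pm\delta$.

Let $\chi_0:S(p,r_-)\to[0,1]$ be continuous, equal to 1 near $c_{r_-}(x_0)$, and supported within $\delta$ of that point. On the shell $\{r_-\le d_p\le r_+\}$, the function $\chi=\chi_0\circ c_{r_-}$ is radially constant and is supported in $\bar B(x_0,4\delta)$. Put
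$$\hat f=\chi f+(1-\chi)d_p+\psi\circ d_p .$$
Here $\psi$ is continuous, nondecreasing and zero near $r_0$. We choose it so that $\hat f<-1$ on the inner sphere and $\hat f>1$ on the outer sphere, for all $t\in J$. Then $\hat f=f$ near $e$, and $\hat f$ strictly increases along every radial segment of the shell.

Let $B=[-1,1]\times J$ and $L=(\hat f,t)^{-1}B$, with fibres $L_b$. For each $b$, every segment $[p,y]$ with $y\in S$ meets $L_b$ exactly once. This defines surjections $q_b:S\to L_b$, continuous in $(y,b)$. Their fibres are fibres of the maps $c_r$, so they are cell-like by (G3).

*Step 2: $L_b\cong S^3$.* We use the amalgamation idea from decomposition theory [Da]. Fix $b$ and write $q_b(y)=c_{\tau(y)}(y)$. Take a fine subdivision $r_-=s_0<\dots<s_n=R$, and put
$$A_j=c_{s_j}(\{\tau\le s_{j+1}\})\subset S(p,s_j),\qquad 0\le j<n.$$
Let $Y_k$ be the quotient of $S(p,s_k)$ in which $y$ and $y'$ are identified whenever $c_{s_j}(y)=c_{s_j}(y')\in A_j$ for some $j<k$. Fibres of the maps $c_s$ are nested or disjoint, so this defines a closed equivalence relation.

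The map $c_{s_k}$ induces a map $Y_{k+1}\to Y_k$. It is injective over the image of the closed saturated set $\bigcup_{j\le k}c_{s_j}^{-1}(A_j)\subset S(p,s_k)$. Over the complement it is a restriction of $c_{s_k}:S(p,s_{k+1})\to S(p,s_k)$. By Lemma 2.2, $Y_n\cong\dots\cong Y_0\cong S^3$.

The class of $y\in S$ in $Y_n$ is $c_{s_j}^{-1}(a)$, where $j$ is least with $a=c_{s_j}(y)\in A_j$. So $S\to Y_n$ is cell-like, and by (Q1) it is a uniform limit of homeomorphisms.

By minimality of $j$, every $y'$ in this class has $\tau(y')>s_j$. Hence $S\to Y_n$ factors as $u\circ q_b$ for a map $u:L_b\to Y_n$.

Some member of the class has $\tau\le s_{j+1}$. So $\hat f(a)$ tends uniformly to the value of $\hat f$ on $L_b$ as the mesh tends to zero. By compactness and strict radial monotonicity, $\tau(y')-s_j\to0$ uniformly over all members $y'$ of all classes. Thus the fibres of $u$ are as small as we like.

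Given $\varepsilon$, make these fibres smaller than $\varepsilon$. Homeomorphisms given by (Q2) for $u\circ q_b$, with sufficiently small control, then satisfy the $\varepsilon$-condition of (Q2) for $q_b$. Hence $L_b\cong S^3$.

*Step 3: local triviality.* Take a small open neighbourhood $V\subset L$ of $e$ in $E$, on which $\hat f=f$ and over which steepness holds. Form $\Phi:L'\to L$ in the same way as $E'$, but insert the models only over $V\cap\bigcup O$. It suffices to show that $L'\to B$ is a bundle. We check (Q3).

On the inserted part, the map to $B$ is a submersion, by steepness. So Lemma 2.2 gives $L'_b\cong L_b\cong S^3$, and the local conditions of (Q3) hold at inserted points.

Let $z\in L_b$ be any other point. Openness at $z$ follows from the sections $b'\mapsto q_{b'}(y)$ of $L\to B$. Let $U$ be an open neighbourhood of $z$ in $L$. Some compact neighbourhood $C$ of the cell-like set $q_b^{-1}(z)$ contracts in $q_b^{-1}U$. The same contraction lies in $q_{b'}^{-1}U$ for $b'$ near $b$. Choose an open $U_1\ni z$ so small that it meets only such fibres and that $q_{b'}^{-1}U_1\subset C$ for all $b'$.

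By (Q1), both $q_{b'}$ and $L'_{b'}\to L_{b'}$ are homotopy equivalences over open sets. So $\Phi^{-1}U_1\cap L'_{b'}$ contracts in $\Phi^{-1}U\cap L'_{b'}$, as required. ∎

## 7. Adapted smoothings

**Definition 7.1.** Fix a scaffold on $M$. A smooth structure on $M'$ is *adapted* if there are a set $K\subset N$ closed in $M'$, a function $h$ on $M'\setminus K$, and a model-smooth vector field $\xi$ on $N\setminus K$, such that:

1. near $K$, the structure is the model structure;
2. $h$ is a smooth submersion, and $h=\tilde f$ near $M'\setminus N$;
3. $\xi h\le-1$ and $\xi\tilde f\le-1$ on $N\setminus K$.

**Proposition 7.2.** *Adapted structures exist, and $M'$ is homeomorphic to $M$. In particular, $M$ is smoothable.*

*Proof.* Let $K$ be the set of points of $N$ at which $\tilde f$ is not steep. It is closed in $M'$ by Proposition 6.1. Choose $\xi$ on $N\setminus K$ with $\xi\tilde f\le-2$, and a neighbourhood $K_1\subset N$ of $K$ that is closed in $M'$.

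By Lemma 3.2 there is a function $h$ on $M'\setminus K$ that equals $\tilde f$ near $M'\setminus N$, is model-smooth near $K_1\setminus K$, and satisfies $\xi h\le-1$. By steepness and Proposition 6.1, $h$ is a topological submersion. Proposition 3.1 extends the model structure near $K_1\setminus K$ over $M'\setminus K$. Together with the model structure on $\operatorname{int}K_1$, this is an adapted structure.

Now $\Phi:M'\to M$ is a cell-like map of 4-manifolds, so $M'\cong M$ by (Q1). ∎

## 8. Uniqueness

**Theorem 8.1.** *Let $\mathcal S_0,\mathcal S_1$ be scaffolds on $M$, and give their resolutions $M_0',M_1'$ adapted structures. Then $M_0'$ and $M_1'$ are diffeomorphic.*

*Proof.* We join the two scaffolds by a scaffold on $E=M\times\mathbb R$, smooth its resolution, and integrate a lift of $\partial_t$.

**Step 1: product regions.** We first choose walls that will keep trajectories from escaping to infinity. If $M$ is compact, put $Y_0=Y_1=\emptyset$. Otherwise choose disjoint closed sets $Y_0,Y_1$ with two properties:

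- $Y_\nu$ contains the frontiers of an exhausting sequence of relatively compact open sets;
- the closure of each patch of $\mathcal S_\nu$ lies in $Y_\nu$ or misses it.

To obtain them, take alternate frontiers of a sufficiently sparse exhaustion, and add the compact patch closures that meet them. Put
$$A_0=M\times(-\infty,0]\ \cup\ Y_0\times(-\infty,2],\qquad A_1=M\times[3,\infty)\ \cup\ Y_1\times[1,\infty),$$
and $A=A_0\sqcup A_1$.

For a patch $O$ of $\mathcal S_0$ we have $(\bar O\times\mathbb R)\cap A_0=\bar O\times(-\infty,a_O]$ with $a_O\in\{0,2\}$. Take $O\times(-\infty,a_O+\frac14)$ as a patch in $E$, with the same label. Treat $\mathcal S_1$ symmetrically. We call the members of this discrete family the *old patches*.

Let $A^*$ be the union of $A$ and the closures of the old patches. Its two parts, coming from $\mathcal S_0$ and $\mathcal S_1$, are disjoint. Near each part, use the field and function of the corresponding scaffold. Then all points near $A$ are good.

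**Step 2: arranging the zeros.** Extend $v$ to a field on $E$, by sliding $v(x,t)$ to $x$ outside a neighbourhood of $A^*$. Choose a discrete family of open sets $V_i\subset U_i\times\mathbb R$ around the closures of the old flat patches. Choose a closed neighbourhood $A^{**}$ of $A^*$ in which all zeros belong to $\bigcup V_i$.

By Proposition 7.2 we may give $M$ an auxiliary smooth structure and Riemannian metric. Near the zero set $Z$, write $v(x,t)=\exp_xw(x,t)$. All the changes below take place where $w$ is small, so $v$ remains a field.

Perturb $w$ outside $A^{**}$ so that there it is smooth near its zeros and transverse to the zero section. Then $Z\setminus A^{**}$ is a 1-manifold. It is oriented by the exact sequence
$$0\to TZ\to TM\oplus\mathbb R\to TM\to0.$$
We fix the sign so that $t$ has positive derivative along $Z$ exactly where $\det D_xw>0$. Choose a 1-submanifold with boundary $Z_1\subset Z\setminus A^{**}$, closed in $E$, with $Z\setminus\operatorname{int}Z_1\subset\bigcup V_i$.

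We now move $Z_1$ by isotopies supported in discrete families of balls missing $A^{**}$. We carry $w$ along, using trivializations of $TM$ over these balls. This preserves the orientation of the zero set.

First cut $Z_1$ into compact arcs at a discrete set of points. By Lemma 4.2 we can push these points to lie over flat charts. Set aside a short arc around each of them, lying over its chart. What remains of $Z_1$ is a discrete family of compact arcs with endpoints over flat charts.

Call an oriented arc *rising* if $t$ has positive derivative along it and the curve is vertical near both endpoints. Inside a thin ball around each remaining arc, replace that arc by a smooth embedded arc with the same ends. We require it to consist alternately of arcs lying over a single flat chart and of rising arcs, beginning and ending with very short arcs of the first kind.

To construct it, choose many points along the arc and perturb them to lie over flat charts. Travel from one to the next by a slightly rising arc, and correct the height while over the chart. General position makes the new arc embedded. Arcs with the same ends in a 5-ball are isotopic, so an isotopy realizes the replacement.

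Now $Z$ minus the interiors of the rising arcs is the union of a discrete family of closed *pieces*. For each $i$ there is one piece $Z^i\subset V_i$, possibly empty, which contains the zeros in $A^{**}\cap V_i$. Every other piece is a compact arc that misses $A^{**}$ and lies over a single flat chart.

A rising arc is the graph of a smooth path $p(t)$. Along it, both $w$ and $w_1(x,t)=\exp_x^{-1}p(t)$ vanish and have $x$-derivative of positive determinant. In normal coordinates $y$ centred at $p(t)$, write $w=Q(y,t)y$ and $w_1=Q_1(y,t)y$, where $Q,Q_1$ take values in $\mathrm{GL}^+(4)$. This group is connected, so we can deform $Q$ to $Q_1$ near the arc, within a thin tube. The zero set does not change, and now $v(x,t)=p(t)$ near each rising arc.

**Step 3: a scaffold on $E$.** Near a rising arc define
$$f(x,t)=\theta_-(t)\,|F_-(x)-F_-(p(t))|^2+\theta_0(t)\,d(x,p(t))+\theta_+(t)\,|F_+(x)-F_+(p(t))|^2 .$$
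Here $F_\pm$ are the charts of the adjacent pieces, and the $\theta$'s form a partition of unity. The function $\theta_\pm$ equals 1 near the corresponding endpoint and is supported where $p$ is constant. By Lemma 4.1 and (G2), $f$ descends toward $v$ at nearby points off the zero set. Extend $f$ from neighbourhoods of $A$ and of the rising arcs to $E$, using cutoffs.

Enlarge the $i$-th old flat patch by a small neighbourhood of the part of $Z^i$ outside it. That part misses $A$. Make small neighbourhoods of the other pieces into new flat patches. If all these neighbourhoods are small, patch closures meet the rising arcs only where $\theta_-$ or $\theta_+$ is locally equal to 1.

The rising arcs are then tracks, and all points near $A\cup Z$ are good. Proposition 5.2 gives a scaffold on $E$ that equals $\mathcal S_\nu\times\mathbb R$ near $A_\nu$.

**Step 4: smoothing away from the tracks.** Form $E'$ and put $A'=\Phi^{-1}A$. Near $\Phi^{-1}A_\nu$ we have the smooth structure of $M'_\nu\times\mathbb R$. Let $\mathcal T$ be the union of the tracks. The map $\Phi$ is a homeomorphism near $\mathcal T$.

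Let $(K,h,\xi)$ be the data of the adapted structure on $M_0'$. For a patch $O$ of $\mathcal S_0$, choose $\delta>0$ so that the scaffold is a product near $\bar O\times(-\infty,a_O+2\delta]$. On $(N_O\setminus K)\times(-\infty,a_O+2\delta]$ put
$$h_E=\theta(t)h+(1-\theta(t))\tilde f,$$
where $0\le\theta\le1$, $\theta=1$ near $(-\infty,a_O]$, and $\theta=0$ for $t\ge a_O+\delta$. This function is steep, by condition (3) of Definition 7.1. Treat $\mathcal S_1$ symmetrically, and put $h_E=\tilde f$ elsewhere.

Let $K_E$ be the union of:

- the sets $(K\cap N_O)\times(-\infty,a_O+2\delta]$ and their analogues for $\mathcal S_1$;
- the closure of the set of points of $N\setminus\mathcal T$ at which $\tilde f$ is not steep;
- the endpoints of the tracks.

By Proposition 6.1 and the last condition on tracks, $K_E$ is closed in $E'$ and lies in $N$. The map $(h_E,t)$ is a topological submersion on $E'\setminus(K_E\cup\mathcal T)$. Near $A'$, the pair $(K_E,h_E)$ is the product of the given data with $\mathbb R$.

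The product and model structures agree near $A'\cap K_E$. Choose a neighbourhood $K_1\subset N$ of $K_E$, closed in $E'$, so small that they agree near $A'\cap K_1$. Where defined, $h_E$ is already model-smooth near $K_1\cap(A'\cup\mathcal T)$. By Lemma 3.2 we can make it model-smooth near $K_1\setminus(K_E\cup\mathcal T)$ while keeping it steep. No change is needed near $A'$, $\mathcal T$ or $E'\setminus N$.

Apply Proposition 3.1 to $(h_E,t)$, relative to $(A'\cup K_1)\setminus(K_E\cup\mathcal T)$, and use the model structure on $\operatorname{int}K_1$. We obtain a smooth structure on $E'\setminus(\mathcal T\setminus\operatorname{int}K_1)$. It is the product structure near $A'$, and $t$ is a smooth submersion.

**Step 5: filling in the tracks.** Around a track over $[a,b]$, take the small compact tube $\{f\le\varepsilon,\ a\le t\le b\}$. Near $t=a$ and $t=b$, the tube is a round ball times an interval in a flat model.

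On the part $\varepsilon/2\le f\le\varepsilon$ of the tube, $(f,t)$ is a proper smooth submersion. Lift $\partial_t$ there to a field that is tangent to the levels of $f$ and standard near both ends. Its flow gives a level-preserving diffeomorphism between the round shells at the two ends. By Cerf's theorem (Q5), this extends to a diffeomorphism of the balls.

We can therefore replace the inside of the tube by a smooth product $D^4\times[a,b]$, with no change near its ends. Do this for all tracks, using a discrete family of tubes that miss $A'$. The result is a smooth 5-manifold $\hat E$ with a submersion $t:\hat E\to\mathbb R$, equal to the products near $A'$.

**Step 6: the diffeomorphism.** Lift $\partial_t$ to a smooth vector field on $\hat E$ that is the product field near $A'$.

If $M$ is compact, then $t$ is proper. Otherwise, over $[0,2]$, the walls given by the frontiers in $Y_0$ are unions of trajectories, and they cut off an exhausting sequence of compact sets. So no trajectory escapes during $[0,2]$, in either time direction. The same holds over $[1,3]$, using $Y_1$.

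The flow is therefore a diffeomorphism from $t^{-1}(0)=M_0'$ onto $t^{-1}(3)=M_1'$. ∎

## 9. Proofs of the main results

**Proof of Theorem B.** Let $M^{\rm sm}$ be the resolution of any scaffold, with any adapted structure. By Corollary 5.3, Proposition 7.2 and Theorem 8.1, it exists, is homeomorphic to $M$, and is unique up to diffeomorphism.

(1) Let $f$ be a Morse function, and put $v=\exp(-\lambda\nabla f)$ for a small positive function $\lambda$. Take small flat patches around the critical points, with twice the normal coordinates as charts. This is a scaffold with $M'=M$. The given smooth structure is adapted, with $h=f$ and $K$ the critical set.

(2) Choose $\varrho$ on $M=X/\Gamma$ so small that the balls of radius $20\varrho$ are evenly and isometrically covered. A scaffold on $M$ then lifts to a scaffold on $X$, each patch lifting to disjoint labelled copies. Its resolution $X'$ is the pullback of the covering $X\to M$ to $M'$. An adapted structure on $M'$ lifts to an adapted structure on $X'$.

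(3) Choose $o\in X$ in a flat chart $(U,F)$, with $F(o)=0$. Let $v(x)$ be the point of $[x,o]$ at distance $\min\{d_o(x),\varrho(x)/2\}$ from $x$. Take $r$ so small that $\bar B(o,2r)\subset U$ and $v\equiv o$ near this ball. For large $\Lambda$ put
$$f=\begin{cases}\max\{|F|^2,\ \Lambda(d_o-r)\}&\text{on }\bar B(o,2r),\\ \Lambda(d_o-r)&\text{elsewhere.}\end{cases}$$
By Lemma 4.1 and the global convexity of $d_o$, the function $f$ descends toward $v$ on $X\setminus o$. With the single flat patch $B(o,r/2)$, this is a scaffold, and $X'=X$.

Apply Propositions 6.1 and 3.1 to $f$ on $X\setminus o$, keeping the chart structure near $\bar B(o,r/4)\setminus o$. This gives an adapted structure with $K=\{o\}$ and $h=f$. In it, $f:X\to[0,\infty)$ is smooth and proper, and its only critical point is a nondegenerate minimum. The gradient flow identifies this smooth manifold with the standard $\mathbb R^4$. ∎

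**Proof of Theorem A.** By parts (2) and (3) of Theorem B, $(X/\Gamma)^{\rm sm}$ has the standard $\mathbb R^4$ as its universal cover. Lift a homeomorphism $X/\Gamma\to(X/\Gamma)^{\rm sm}$ to universal covers. The lift conjugates $\Gamma$ to the group of smooth deck transformations. ∎

**Proof of Corollary C.** Riemannian metrics have curvature locally bounded above. So the first statement follows from Theorem B.

Let $Y$ be a connected homology 4-manifold of curvature locally bounded above. By [LN2, Theorem 1.2], its set $\Sigma$ of non-manifold points is locally finite. Then $M=Y\setminus\Sigma$ is admissible. Take $\varrho<\operatorname{dist}(\cdot,\Sigma)/20$.

Let $A\subset M$ be a discrete union of small closed punctured balls around the points $s\in\Sigma$. Near $A$, put $f=d_s$, and let $v(x)$ be the point of $[x,s]$ at distance $\varrho(x)/2$ from $x$. Extend $f$ and $v$ to $M$. Using an auxiliary smoothing, as in Step 2 of §8, make the zeros of $v$ discrete and push them into flat charts. Surround them by small flat patches.

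Propositions 5.2 and 7.2 give a smooth manifold $M'$ in which each $d_s$ is a smooth submersion on its punctured ball, proper onto its image. That punctured ball is therefore the product of a closed smooth 3-manifold and a half-open interval. So $M'\cup\Sigma$ is a smooth manifold with boundary, with cones attached along the boundary. Such a space is triangulable.

Finally, by (Q1) there is a homeomorphism $M'\to M$ within $\frac12\operatorname{dist}(\Phi(\cdot),\Sigma)$ of $\Phi$. It extends to a homeomorphism $M'\cup\Sigma\to Y$. ∎
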